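\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\e{\varepsilon}
\def\re{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\oH{{\overline H}}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\de{\delta}
\def\vr{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spn}{span}

\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Theorem}[Thm]{\bf Theorem}
\newtheorem{Lemma}[Thm]{\bf Lemma}
\newtheorem{Proposition}[Thm]{\bf Proposition}
\renewcommand{\proofname}{{\bf Proof}}

\title{Homogenization on universal covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We homogenize coercive Hamilton--Jacobi equations, convex or not, on the
universal cover of any closed manifold. The limit equation lives on a Banach
space, often of infinite dimension, whose dual is the space of quasimorphisms
of the fundamental group. The error is $O(1/|\log\e|)$, and this is optimal on
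every negatively curved manifold.
\end{abstract}

\maketitle

\section{Introduction}

\parskip +3pt

Our purpose is to obtain a homogenized Hamilton--Jacobi equation from the
universal cover of a closed manifold, with no hypothesis on the fundamental
group, and to find the rate of convergence. On a negatively curved manifold the
limit is an equation in infinitely many variables, even when the first homology
vanishes.

Let $M$ be a closed connected riemannian manifold. A {\it Hamiltonian} will be
a locally Lipschitz function $H:T^*M\to\re$ such that $H(x,p)\to+\infty$ as
$|p|\to\infty$. We also write $H$ for its lift to a covering space, where we
consider the problem
\begin{gather}
\partial_tv^\e+H(x,\tfrac1\e\,\partial_xv^\e)=0, \label{ve1}\\
v^\e(x,0)=f_\e(x). \label{ve2}
\end{gather}
For the cover $\re^n\to\T^n$ this is the problem of Lions, Papanicolaou and
Varadhan \cite{LPV}, written in the fast variable. If $f_\e(x)=f(\e x)$, then
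$v^\e(x,t)$ is close to $u(\e x,t)$, where $u$ solves an equation with constant
coefficients
\begin{gather}
\partial_tu+\oH(\partial_zu)=0, \label{u1}\\
u(z,0)=f(z). \label{u2}
\end{gather}
The error is $O(\e^{1/3})$ by the method of Capuzzo-Dolcetta and Ishii
\cite{CDI}, and Tran and Yu \cite{TY} proved that it is $O(\e)$ for convex $H$.

Contreras, Iturriaga and Siconolfi \cite{CIS} found the corresponding statement
for Tonelli Hamiltonians on the abelian covers of any $M$. The slow variable
$\e x$ becomes $\e$ times the vector of primitives of a basis of closed
$1$-forms modulo exact ones. The limit space is $H_1(M,\re)$ and $\oH$ is
Mather's alpha function. Sorrentino \cite{So} extended this to nilpotent groups
of symmetries. These results rely on polynomial growth. For a hyperbolic
homology sphere their limit space is a point.

Three difficulties appear on the universal cover $X$, with deck group
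$\Ga\simeq\pi_1(M)$.
\begin{enumerate}
\item If $\Ga$ grows exponentially, the spaces $(X,\e d)$ have no locally
compact limit, and it is not clear what the slow variable should be.
\item An exactly equivariant slow variable with values in a vector space factors
through the abelian cover. Without exact equivariance there is no cell problem
on the compact manifold $M$.
\item The slow variable that we shall use has infinitely many components. The
constants in the finite dimensional estimates depend on the dimension, and one
must also say what a solution of \eqref{u1} is.
\end{enumerate}

We answer the first one by asking for equivariance only up to a bounded error,
which disappears after multiplication by $\e$. Recall that $\phi:\Ga\to\re$ is a
{\it quasimorphism} if its defect
$$
D(\phi)=\sup_{g,h\in\Ga}|\phi(gh)-\phi(g)-\phi(h)|
$$
is finite, and is {\it homogeneous} if $\phi(g^m)=m\,\phi(g)$ for all $m\in\Z$.
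Fix a finite generating set $\mathcal S$ of $\Ga$. Let $Q$ be the space of
homogeneous quasimorphisms with the norm
$$
\|\phi\|=\max\Big\{D(\phi),\ \max_{s\in\mathcal S}|\phi(s)|\Big\}.
$$
The elements of zero defect form the subspace $H^1(M,\re)$. Evaluation at
$g\in\Ga$ is a bounded functional $\de_g\in Q^*$, and
\begin{equation}\label{delta}
\|\de_{gh}-\de_g-\de_h\|\le1,\qquad \de_{g^m}=m\,\de_g .
\end{equation}
Our limit space is the separable Banach space
$$
E=\overline{\spn}\,\{\de_g\mid g\in\Ga\}\subset Q^* .
$$
Choose a smooth compactly supported $\chi\ge0$ on $X$ with
$\sum_g\chi(g^{-1}x)=1$, and put
\begin{equation}\label{defG}
G:X\to E,\qquad G(x)=\sum_{g\in\Ga}\chi(g^{-1}x)\,\de_g,\qquad F_\e=\e\,G .
\end{equation}
Another choice of $\chi$ changes $G$ by a bounded amount, and another choice of
$\mathcal S$ gives an equivalent norm. Item (c) below says that $G$ contains
every slow variable on which $\Ga$ acts by translations up to a bounded error.

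\begin{Proposition}\label{Pspace}
The dual of $E$ is $Q$, isometrically. Moreover:
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item $G$ is Lipschitz, and $\|G(gx)-G(x)-\de_g\|\le1$ for all $g$ and $x$.
\item For every $z\in E$ there are $x_\e\in X$ with $\lim_\e F_\e(x_\e)=z$.
\item Let $B$ be a Banach space and $G':X\to B$ a continuous map. Suppose that
$\sup_{g,x}\|G'(gx)-G'(x)-\tau(g)\|<\infty$ for some $\tau:\Ga\to B$. Then there
is a bounded linear map $A:E\to B$ such that $G'-A\circ G$ is bounded.
\end{enumerate}
\end{Proposition}

The functions $G_\phi=\phi\circ G$, $\phi\in Q$, play the role of the linear
functions on $\re^n$. Write $T_tw$ for the viscosity solution at time $t$ of
$\partial_tv+H(x,\partial_xv)=0$ on $X$ with Lipschitz initial datum $w$. The
next statement takes the place of the cell problem.

\begin{Proposition}\label{Peff}
For every $\phi\in Q$ there is a unique number $\oH(\phi)$ such that
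$$
\sup_{x\in X,\;t\ge0}\big|\,T_tG_\phi(x)-G_\phi(x)+t\,\oH(\phi)\,\big|<\infty .
$$
The effective Hamiltonian $\oH:Q\to\re$ is weak$^*$ continuous on bounded sets.
\end{Proposition}

As for the third difficulty, we test equation \eqref{u1} on finite dimensional
subspaces. Let $u:E\times[0,+\infty[\to\re$ be Lipschitz and let $S\subset E$ be
a subspace of finite dimension. An {\it $S$-superdifferential} of $u$ at
$(z,t)$, $t>0$, is a pair $(p,a)\in S^*\times\re$ such that
$$
u(z+v,t+s)\le u(z,t)+p(v)+a\,s+o(\|v\|+|s|),\qquad v\in S .
$$
The opposite inequality defines {\it $S$-subdifferentials}. We call $u$ a
{\it viscosity solution} of \eqref{u1} if there is $\La$ with the following
property. For every $S$ and every $S$-superdifferential (resp.\
$S$-subdifferential) $(p,a)$ of $u$, there is $\phi\in Q$ with
$$
\phi|_S=p,\qquad \|\phi\|\le\La,\qquad
a+\oH(\phi)\le0\quad(\text{resp. }\ge0).
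$$
When $\dim E<\infty$ this is the usual notion, by fact (V2) of
Section~\ref{Shom}. In general, weak$^*$ continuity of $\oH$ shows that a
solution satisfies \eqref{u1} wherever it is G\^ateaux differentiable.

\begin{Theorem}\label{TA}
Let $H$ be a Hamiltonian on a closed manifold $M$ and let $f:E\to\re$ be
Lipschitz. The problem \eqref{u1}--\eqref{u2} has a unique Lipschitz viscosity
solution $u$. If $f_\e:X\to\re$ is Lipschitz and $v^\e$ is the viscosity solution
of \eqref{ve1}--\eqref{ve2} on the universal cover, then for all $x\in X$,
$t\ge0$ and $\e>0$
\begin{equation}\label{rate}
\big|v^\e(x,t)-u(F_\e(x),t)\big|\le
\sup_X|f_\e-f\circ F_\e|+\frac{C\,t}{\log(2+t/\e)} .
\end{equation}
The constant $C$ depends on $f$ only through its Lipschitz constant, and does
not depend on $f_\e$.
\end{Theorem}

The logarithm cannot be improved, even for geodesic flows. For the class of
acylindrically hyperbolic groups see \cite{Os}. It contains the non-elementary
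word hyperbolic groups.

\begin{Theorem}\label{TB}
Suppose that either
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item $\Ga$ is acylindrically hyperbolic and $H(x,p)=|p|$, or
\item $\dim M\ge2$, $M$ has negative sectional curvature and
$H(x,p)=\frac12|p|^2$.
\end{enumerate}
There is $c>0$ such that for every sequence $\e_j\to0$ one can find a Lipschitz
function $f:E\to\re$ and points $x_j\in X$ for which, with $f_\e=f\circ F_\e$,
$$
v^{\e_j}(x_j,1)-u(F_{\e_j}(x_j),1)\ge\frac c{|\log\e_j|}
\qquad\text{for all large }j .
$$
\end{Theorem}

We add some remarks on the scope of these results and on their sources.

1) If $\Ga$ is amenable then $Q=H^1(M,\re)$, and we are back in the setting of
\cite{CIS}. In the cases of Theorem~\ref{TB} the dimension of $E$ is infinite.
By Bavard duality, the norm of $E$ on homologically trivial chains is equivalent
to stable commutator length. For these facts see \cite{Ca}, \cite{Os}.

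2) Convergence of spaces is defined in \cite{CIS} by an upper bound on distances,
a lower bound and a density condition. Proposition~\ref{Pspace} gives the first
and the last. The lower bound fails in general, and we claim nothing about
initial data that are not asymptotically functions of $F_\e$. The space $E$ can
be trivial for an infinite group, as happens for irreducible cocompact lattices
of higher rank \cite{BM}.

3) Theorem~\ref{TA} comes from cutting paths into pieces of length $n$. This
places every macroscopic velocity within $O(1/n)$ of a subspace of dimension
$e^{O(n)}$. Calegari and Maher \cite{CM} use a decomposition into pieces of
logarithmic length to estimate the stable commutator length of random words. On
that subspace we regard $T_n$ as a monotone scheme, in the spirit of \cite{BS},
and use a quadratic penalization as in \cite{CDI}.

\subsection{Convex Hamiltonians}\quad

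Suppose that $H$ is Tonelli, that is, $C^2$, superlinear and with positive
definite Hessian on the fibers. Let $L$ be its Lagrangian and $\vr_t$ the
Euler--Lagrange flow. Let $\mathcal M$ be the set of $\vr_t$-invariant Borel
probabilities with compact support. For $v\in TM$ put
$$
b_t(v)=\sum_\ga\chi(\ga(0))\,\big(G(\ga(t))-G(\ga(0))\big),
$$
where $\ga$ runs over the lifts to $X$ of the trajectory of $v$.

\begin{Theorem}\label{TC}
Let $H$ be Tonelli. Every $\mu\in\mathcal M$ has a rotation vector
$\rho(\mu)=\lim_{t\to\infty}\frac1t\int b_t\,d\mu\in E$, and
\begin{align}
\oH(\phi)&=\max_{\mu\in\mathcal M}\Big\{\phi(\rho(\mu))-\int L\,d\mu\Big\},
\label{alpha}\\
u(z,t)&=\inf_{\mu\in\mathcal M}\Big\{f\big(z-t\rho(\mu)\big)+t\int L\,d\mu\Big\}.
\label{lax}
\end{align}
\end{Theorem}

Thus $\oH$ extends Mather's alpha function \cite{Mat} from $H^1(M,\re)$ to $Q$.
For hyperbolic surfaces, the pairing of bounded cohomology with geodesic
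currents goes back to \cite{BG} and \cite{Pi}.

The extension carries information that the abelian cover loses. Ma\~n\'e's
critical value of the universal cover is, by \cite{CIPP},
\begin{equation}\label{cu}
\begin{aligned}
c_u&=\inf\Big\{e\ \Big|\ \oint_\ga(L+e)\ge0
\text{ for every closed curve $\ga$ in }X\Big\}\\
&=\inf_{w\in C^\infty(X)}\ \sup_{x\in X}H(x,d_xw).
\end{aligned}
\end{equation}
It equals the minimum of the alpha function when $\Ga$ is amenable \cite{FM},
but it can be strictly smaller on a surface of higher genus \cite{PP}.

\begin{Theorem}\label{TD}\quad
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item If $\Ga$ is word hyperbolic and $H$ is Tonelli, then $\inf_Q\oH=c_u$.
\item If $M$ has negative curvature and $H=\frac12|p|^2$, then the length of
the closed geodesic in the class of $g\neq1$ is
$$
\ell(g)=\max\{\phi(g)\mid \phi\in Q,\ \oH(\phi)\le\tfrac12\}.
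$$
\end{enumerate}
\end{Theorem}

By the marked length spectrum rigidity theorem of Otal \cite{Ot} and Croke
\cite{Cr}, item (b) implies that a negatively curved metric on a closed surface
is determined up to isometry by its homogenized equation.

\subsection{Subcovers}\quad

When the datum depends on finitely many quasimorphisms, the limit is an ordinary
Hamilton--Jacobi equation and the rate is a power of $\e$.

\begin{Theorem}\label{TE}
Let $W\subset Q$ be a subspace of finite dimension and let $\pi:E\to W^*$ be the
restriction map. Let $f_0:W^*\to\re$ be Lipschitz, $f=f_0\circ\pi$ and
$f_\e=f\circ F_\e$. Then $u(z,t)=u_0(\pi z,t)$, where $u_0$ is the viscosity
solution on $W^*$ with Hamiltonian $\oH|_W$ and datum $f_0$, and
$$
\big|v^\e(x,t)-u_0(\pi F_\e(x),t)\big|\le C\,\e^{1/3}\,t^{2/3}.
$$
\end{Theorem}

For $W=H^1(M,\re)$ the map $\pi\circ G$ descends to the maximal free abelian
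cover. This case and its rational subspaces give the theorems of \cite{CIS} for
Lipschitz data.

\section{The limit space}\label{Sspace}

Fix $o\in X$ and let $\Delta=\diam M$, so that every point of $X$ lies within
$\Delta$ of the orbit $\Ga o$. We recall from \cite{Ca} that for any
quasimorphism $q$ the limit $\bar q(g)=\lim_m q(g^m)/m$ is homogeneous, with
$|\bar q-q|\le D(q)$ and hence $D(\bar q)\le4D(q)$.

\medskip
\noindent{\bf Proof of Proposition~\ref{Pspace}:}

Each $\phi\in Q$ defines a functional on $E$ of norm at most $\|\phi\|$.
Conversely let $\lambda\in E^*$. By \eqref{delta}, and because $\|\de_s\|\le1$
for $s\in\mathcal S$, the function $\phi(g)=\lambda(\de_g)$ belongs to $Q$ and
$\|\phi\|\le\|\lambda\|$. It induces $\lambda$. So $E^*=Q$, and in particular
$Q$ is complete.

(a) We have $G(gx)=\sum_h\chi(h^{-1}x)\,\de_{gh}$, and the inequality follows
from \eqref{delta}. The map $G$ is smooth. If $d(x,g_0o)\le\Delta$, its
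derivative at $x$ is
$$
\sum_g d_x(\chi\circ g^{-1})\,(\de_g-\de_{g_0}).
$$
In the nonzero terms $g_0^{-1}g$ lies in a fixed finite set, and
$\|\de_g-\de_{g_0}\|\le\|\de_{g_0^{-1}g}\|+1$. Hence the derivative is bounded.

(b) If $z=\sum_{i=1}^m\lambda_i\de_{g_i}$, take
$x_\e=g_1^{\lfloor\lambda_1/\e\rfloor}\cdots g_m^{\lfloor\lambda_m/\e\rfloor}o$.
Then $F_\e(x_\e)=z+O(\e)$. Such $z$ are dense, so the distance from any point of
$E$ to $F_\e(X)$ tends to zero.

(c) The hypothesis gives a bound $D$ for $\|\tau(gh)-\tau(g)-\tau(h)\|$. For
$\lambda\in B^*$ of norm one, $q=\lambda\circ\tau$ is a quasimorphism and
$|q(g^m)/m-\bar q(g)|\le D/m$. So $\tau(g^m)/m$ is a Cauchy sequence in $B$. Its
limit $\bar\tau(g)$ satisfies $\|\bar\tau(g)-\tau(g)\|\le D$, and the functions
$\lambda\circ\bar\tau$ are bounded in $Q$. Therefore $\de_g\mapsto\bar\tau(g)$
extends to a bounded linear map $A:E\to B$. The map $G'-A\circ G$ is bounded on
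the ball of radius $\Delta$ about $o$, and it is $\Ga$-invariant up to a uniform
error. So it is bounded.
\qed

\medskip

Here is a consequence of (c). Let $\sigma:X\times X\to\re$ be continuous and
invariant under the diagonal action of $\Ga$, and suppose that
$\sigma(x,y)+\sigma(y,z)-\sigma(x,z)$ is bounded. Taking $G'=\sigma(o,\cdot)$ and
$\tau(g)=\sigma(o,go)$, we get $\phi\in Q$ with
\begin{equation}\label{sigma}
G_\phi(y)-G_\phi(x)=\sigma(x,y)+O(1),\qquad
\phi(g)=\lim_m\tfrac1m\,\sigma(x,g^mx).
\end{equation}

From now on $K$ is a Lipschitz constant for $G$. For an integer $n\ge1$ let
$$
E_n=\spn\{\de_g\mid d(o,go)\le n+2\Delta\}.
$$

\begin{Lemma}\label{Lcut}
There is $C$ such that $\dim E_n\le e^{Cn}$ and, for all $x,y\in X$ and $n\ge1$,
one can write $G(y)-G(x)=v+r$ with
$$
v\in E_n,\qquad \|v\|\le C\big(1+d(x,y)\big),\qquad
\|r\|\le C\Big(1+\frac{d(x,y)}n\Big).
$$
\end{Lemma}

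\begin{proof}
The bound on the dimension holds because $\Ga o$ grows at most exponentially.
Divide a minimal geodesic from $x$ to $y$ into $m\le1+d(x,y)/n$ arcs of length at
most $n$, with endpoints $x_0,\dots,x_m$. Choose $g_i$ with
$d(x_i,g_io)\le\Delta$ and put
$$
v=\sum_{i=1}^m\de_{g_{i-1}^{-1}g_i}\in E_n .
$$
By \eqref{delta}, $\|\de_{g_m}-\de_{g_0}-v\|\le m$. By
Proposition~\ref{Pspace}(a), $\|G(x_i)-\de_{g_i}\|$ is uniformly bounded. This
gives the estimate on $r$. The estimate on $v$ follows since $G$ is Lipschitz.
\end{proof}

\section{Homogenization in the universal cover}\label{Shom}

We use two standard properties of the semigroup $T_t$ on Lipschitz functions,
see \cite{CL}, \cite{Ba}. Their proofs apply on $X$ because the metric and $H$
are lifted from a compact manifold.
\begin{itemize}
\item[(T1)] $T_t$ preserves order, and commutes with the addition of constants
and with deck transformations. In particular it does not increase uniform
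distances.
\item[(T2)] For each $\lambda$ there is $\kappa$ such that, if $w$ and $w'$ are
$\lambda$-Lipschitz, then $T_tw(x)$ is $\kappa$-Lipschitz in $x$ and in $t$ on
$X\times[0,+\infty[$, and
$$
T_tw(x)-T_tw'(x)\le\max_{d(x,y)\le\kappa t}\big(w(y)-w'(y)\big).
$$
\end{itemize}
The Lipschitz bound is uniform in time because of coercivity.

Fix $\La\ge1$ and let $\kappa$ correspond to $\lambda=K\La$. In this section the
constants $C$, $C_0$, $C_1$, $C_2$ may depend on $\La$. They never depend on $n$,
on $t$ or on a subspace of $E$.

\medskip
\noindent{\bf Proof of Proposition~\ref{Peff}:}

Let $\|\phi\|\le\La$ and $r_t=T_tG_\phi-G_\phi$. We know that
$|G_\phi\circ g-G_\phi-\phi(g)|\le\La$. By (T1) the same inequality holds with
$T_tG_\phi$ in place of $G_\phi$. Hence $|r_t\circ g-r_t|\le2\La$ for all
$g\in\Ga$. The functions $r_t$ are uniformly Lipschitz, so with $a(t)=r_t(o)$
$$
|T_tG_\phi-G_\phi-a(t)|\le C\qquad\text{on }X .
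$$
Apply $T_s$ and evaluate at $o$. This gives $|a(t+s)-a(t)-a(s)|\le C$. Thus
$a+C$ is subadditive and $a-C$ is superadditive. By Fekete's lemma $a(t)/t$ has a
limit $-\oH(\phi)$, and $|a(t)+t\oH(\phi)|\le C$. Therefore
\begin{equation}\label{cell}
|T_tG_\phi-G_\phi+t\,\oH(\phi)|\le C\qquad\text{for }\|\phi\|\le\La,\ t\ge0 .
\end{equation}
Uniqueness of $\oH(\phi)$ is clear. If also $\|\psi\|\le\La$, then (T2) and
Lemma~\ref{Lcut} give
$$
|T_tG_\phi(o)-T_tG_\psi(o)|\le
C(1+t)\,\|(\phi-\psi)|_{E_n}\|+C\big(1+\tfrac tn\big).
$$
Dividing by $t$ and letting $t\to\infty$, we obtain for every $n$
\begin{equation}\label{cont}
|\oH(\phi)-\oH(\psi)|\le C_0\Big(\|(\phi-\psi)|_{E_n}\|+\frac1n\Big).
\end{equation}
Since $\dim E_n<\infty$, this proves weak$^*$ continuity on the ball of radius
$\La$.
\qed

\medskip

To solve the limit problem we need two elementary facts about Lipschitz functions
in finite dimensions. They hold for subdifferentials as well.
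\begin{itemize}
\item[(V1)] If $u_j\to u$ locally uniformly, each $S$-superdifferential of $u$ is
a limit of $S$-superdifferentials of the $u_j$.
\item[(V2)] If $S\subset S'$, each $S$-superdifferential of $u$ is a limit of
pairs $(p_j|_S,a_j)$, where the $(p_j,a_j)$ are $S'$-superdifferentials of $u$.
\end{itemize}
For both, take a $C^1$ test function which touches $u$ strictly from above on
$(z+S)\times\re$, and follow the local maximum. For (V2), first choose a euclidean
structure on $S'$, extend the test function by orthogonal projection and add $j$
times the squared distance to $z+S$. The differential of this term vanishes on
$S$.

Let $f$ be $\La$-Lipschitz. For a finite dimensional subspace $S\supset E_n$
define
$$
H_S(p)=\inf_{\|\psi\|\le\La}\big\{\oH(\psi)+C_0\|p-\psi|_S\|\big\},
\qquad p\in S^* .
$$
This is a Lipschitz function, and by \eqref{cont}
\begin{equation}\label{HS}
\oH(\phi)-\frac{C_0}n\le H_S(\phi|_S)\le\oH(\phi)
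\qquad\text{for }\|\phi\|\le\La .
\end{equation}
By the Hahn--Banach theorem every $p\in S^*$ with $\|p\|\le\La$ is such a
restriction $\phi|_S$.

Define $u_S$ on $E\times[0,+\infty[$ by solving
$\partial_tu+H_S(\partial_zu)=0$ with datum $f$ on each affine subspace $z+S$
separately. For any $z'\in E$ the function $u_S(\cdot+z',t)$ solves the same
problems with datum $f(\cdot+z')$. By comparison, $u_S$ is $\La$-Lipschitz in $z$
on the whole of $E$. By \eqref{cont} and \eqref{HS}, $|H_S|\le C$ on the ball of
radius $\La$, so $u_S$ is $C$-Lipschitz in $t$.

\begin{Proposition}\label{Plimit}
The problem \eqref{u1}--\eqref{u2} has a unique Lipschitz viscosity solution $u$,
and
\begin{equation}\label{uuS}
|u-u_S|\le C_0\,t/n\qquad\text{whenever }S\supset E_n .
\end{equation}
\end{Proposition}

\begin{proof}
Let $E_n\subset S\subset S'$. By \eqref{HS}, $|H_{S'}(p)-H_S(p|_S)|\le C_0/n$ when
$\|p\|\le\La$. By (V2), on each affine subspace parallel to $S$ the function
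$u_{S'}$ is a subsolution of $\partial_tu+H_S=C_0/n$ and a supersolution of
$\partial_tu+H_S=-C_0/n$. The finite dimensional comparison principle gives
$|u_{S'}-u_S|\le C_0t/n$. Hence $u_S$ converges, along the directed set of finite
dimensional subspaces, to a Lipschitz function $u$ which satisfies \eqref{u2} and
\eqref{uuS}.

Let $S$ be any finite dimensional subspace and $(p,a)$ an $S$-superdifferential
of $u$. Put $S_n=S+E_n$. By (V1) and (V2) there are $S_n$-superdifferentials
$(p_n,a_n)$ of $u_{S_n}$ with $p_n|_S\to p$ and $a_n\to a$. Extend $p_n$ to
$\phi_n\in Q$ with $\|\phi_n\|\le\La$. By \eqref{HS},
$a_n+\oH(\phi_n)\le C_0/n$. A weak$^*$ limit point $\phi$ of the $\phi_n$ extends
$p$, and $a+\oH(\phi)\le0$ by Proposition~\ref{Peff}. Subdifferentials are
treated in the same way. So $u$ is a solution.

Given two solutions, take $\La$ large enough for both. By \eqref{HS}, on each
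affine subspace parallel to $S=E_n$ they are subsolutions of $\partial_tu+H_S=0$
and supersolutions of $\partial_tu+H_S=-C_0/n$. So they differ by at most
$C_0t/n$, for every $n$.
\end{proof}

The next lemma is the main estimate. The dimension appears only in a term that
does not grow with time.

\begin{Lemma}\label{Lmain}
Let $S=E_n$ and $N=\max\{1,\dim S\}$. Then for all $x\in X$ and $t\ge0$
$$
\big|T_t(f\circ G)(x)-u_S(G(x),t)\big|\le C\Big(Nn^2+\frac tn\Big).
$$
\end{Lemma}

\begin{proof}
By John's theorem there is a euclidean norm $|\cdot|$ on $S$ with
$\|v\|\le|v|\le\sqrt N\,\|v\|$. Put $R=Nn^2$ and, for $z\in E$ and $t\ge0$,
\begin{equation}\label{sup}
w(z,t)=\max_{v\in S,\ s\ge0}
\Big\{u_S(z+v,s)-\frac{|v|^2+(s-t)^2}{2R}\Big\}.
\end{equation}
The function $w$ is $\La$-Lipschitz in $z\in E$. Since $\|v\|\le|v|$, the
Lipschitz bounds on $u_S$ give a constant $C_1\ge1$ such that
\begin{equation}\label{wu}
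0\le w-u_S\le C_1R,
\end{equation}
and such that every maximizer in \eqref{sup} has $|s-t|\le C_1R$. Write
$w_t(x)=w(G(x),t)$. We claim that
\begin{equation}\label{step}
w_t\le T_n\,w_{t-n}+C\qquad\text{for }t>C_1R .
\end{equation}

Fix $x$, let $z=G(x)$ and let $(v,s)$ be a maximizer in \eqref{sup}. Then $s>0$,
and
$$
p=\frac{\langle v,\cdot\rangle}R,\qquad a=\frac{s-t}R
$$
form an $S$-superdifferential of $u_S$ at $(z+v,s)$. So $\|p\|\le\La$ and
$a+H_S(p)\le0$. Extend $p$ to $\phi\in Q$ with $\|\phi\|\le\La$. By \eqref{HS},
\begin{equation}\label{aH}
n\,\big(a+\oH(\phi)\big)\le C_0 .
\end{equation}
For $v'\in S$, use $(v-v',s)$ as a competitor in the definition of
$w(z+v',t-n)$. This gives
\begin{equation}\label{semi}
w(z+v',t-n)\ge w(z,t)+p(v')-a\,n-\frac{|v'|^2+n^2}{2R}.
\end{equation}
Let $d(x,y)\le\kappa n$. By Lemma~\ref{Lcut}, $G(y)=z+v'+r$ with $v'\in S$,
$\|v'\|\le Cn$ and $\|r\|\le C$. Then $|v'|^2\le CNn^2$, so the last term in
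\eqref{semi} is bounded. Both $w(\cdot,t-n)$ and $\phi$ are $\La$-Lipschitz on
$E$, so the remainder $r$ also costs a bounded amount. We obtain
$$
w_{t-n}(y)\ge w_t(x)+G_\phi(y)-G_\phi(x)-a\,n-C
\qquad\text{if }d(x,y)\le\kappa n .
$$
Both sides are $K\La$-Lipschitz functions of $y$. By (T2), \eqref{cell} and
\eqref{aH},
$$
T_n\,w_{t-n}(x)\ge w_t(x)-n\,\big(a+\oH(\phi)\big)-C\ge w_t(x)-C .
$$
This proves \eqref{step}.

For $t\le C_1R$, each of the functions $w_t$, $u_S(G(\cdot),t)$ and
$T_t(f\circ G)$ is within $CR$ of $f\circ G$, and the lemma holds. For $t>C_1R$
let $j$ be the least integer such that $t_0=t-jn\le C_1R$. Then $t_0\ge0$.
Iterating \eqref{step} with the help of (T1), and using \eqref{wu},
$$
u_S(G(\cdot),t)\le w_t\le T_{jn}\,w_{t_0}+Cj
\le T_t(f\circ G)+CR+C\,\frac tn .
$$
For the opposite inequality, replace the maximum in \eqref{sup} by a minimum and
change the sign of the quadratic term. The same argument then applies, with
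subdifferentials.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{TA}:}

Existence and uniqueness are in Proposition~\ref{Plimit}. By Lemma~\ref{Lcut},
$Nn^2\le e^{C_2n}$. So Lemma~\ref{Lmain} and \eqref{uuS} give, for every $n$,
$$
\big|T_t(f\circ G)(x)-u(G(x),t)\big|\le C\Big(e^{C_2n}+\frac tn\Big).
$$
For $t\ge e^{2C_2}$ take $n=\lfloor\log t/(2C_2)\rfloor$. For smaller $t$ the left
side is at most $Ct$. In both cases
\begin{equation}\label{unit}
\big|T_t(f\circ G)(x)-u(G(x),t)\big|\le\frac{C\,t}{\log(2+t)} .
\end{equation}
The solution of \eqref{ve1}--\eqref{ve2} is
$v^\e(\cdot,t)=\e\,T_{t/\e}(f_\e/\e)$. The datum $z\mapsto f(\e z)/\e$ is again
$\La$-Lipschitz, and its limit solution is $u(\e z,\e t)/\e$. Applying
\eqref{unit} to this datum at time $t/\e$ gives \eqref{rate} when
$f_\e=f\circ F_\e$. The general case follows from (T1).
\qed

\section{Convex Hamiltonians}\label{Sconvex}

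In this section $H$ is Tonelli. The semigroup is then given by the Lax--Oleinik
formula
\begin{equation}\label{LO}
T_tw(x)=\min_{\ga(t)=x}\Big\{w(\ga(0))+\int_0^tL(\ga,\dot\ga)\Big\}.
\end{equation}
By \eqref{cell}, every absolutely continuous curve in $X$ satisfies
\begin{equation}\label{dom}
G_\phi(\ga(t))-G_\phi(\ga(0))-\int_0^tL(\ga,\dot\ga)\le t\,\oH(\phi)+C .
\end{equation}
For the minimizers in \eqref{LO} with $w=G_\phi$, the left side is at least
$t\,\oH(\phi)-C$.

\medskip
\noindent{\bf Proof of Theorem~\ref{TC}:}

The increments of $G$ along two lifts of a curve differ by at most $2$ in norm.
So the continuous maps $b_t$ satisfy $\|b_{t+s}-b_t-b_s\circ\vr_t\|\le6$.
Integrate, and apply Fekete's lemma after composing with any $\phi$ of norm one.
It follows that $\frac1t\int b_t\,d\mu$ is Cauchy in $E$, and that its limit
satisfies
\begin{equation}\label{rho}
\Big\|\rho(\mu)-\frac1t\int b_t\,d\mu\Big\|\le\frac6t .
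\end{equation}
Integrating \eqref{dom} we get $\phi(\rho(\mu))-\int L\,d\mu\le\oH(\phi)$ for all
$\mu\in\mathcal M$.

Let $\ga_t$ be a minimizer for $T_tG_\phi(o)$. It is a trajectory whose initial
momentum is a value of $dG_\phi$. So its energy, and hence its speed, is bounded
independently of $t$. Let $\mu_t$ be the probability on $TM$ uniformly
distributed on the projection of $(\ga_t,\dot\ga_t)|_{[0,t]}$. Let
$\mu\in\mathcal M$ be a limit point of $\mu_t$ as $t\to\infty$. For $1\le s\le t$
the integral of $G(\ga_t(\tau+s))-G(\ga_t(\tau))$ over $\tau\in[0,t]$ telescopes,
and therefore
$$
\frac1s\int b_s\,d\mu_t=\frac{G(\ga_t(t))-G(\ga_t(0))}t
+O\Big(\frac1s+\frac st\Big).
$$
Apply $\phi$, let $t\to\infty$ and use \eqref{rho}. We obtain
$\phi(\rho(\mu))-\int L\,d\mu\ge\oH(\phi)-C/s$ for every $s$. This proves
\eqref{alpha}.

Let $f$ be $\La$-Lipschitz and let $\eta>0$. The ball $\|\phi\|\le\La$ is
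weak$^*$ compact and $\oH$ is continuous on it. So there are
$\mu_1,\dots,\mu_m\in\mathcal M$, with $\mu_1$ prescribed arbitrarily, such that
$$
h(\phi)=\max_i\Big\{\phi(\rho(\mu_i))-\int L\,d\mu_i\Big\}
$$
satisfies $\oH-\eta\le h\le\oH$ on that ball. The function $h$ depends only on
the restriction of $\phi$ to $S=\spn\{\rho(\mu_i)\}$. Let $u_h$ solve
$\partial_tu+h(\partial_zu)=0$ with datum $f$ on the affine subspaces parallel to
$S$. By comparison, $u\le u_h\le u+\eta t$. By the Hopf--Lax formula, $u_h$ is the
minimum of the expression in \eqref{lax} over the convex combinations of the
$\mu_i$. Since $\eta$ and $\mu_1$ are arbitrary, \eqref{lax} follows.
\qed

\medskip

The construction in the next lemma is that of Barge and Ghys \cite{BG}.

\begin{Lemma}\label{Lneg}
Let $M$ have negative curvature and let $H=\frac12|p|^2$. Then
\begin{equation}\label{closed}
\oH(\phi)\ge\frac{\phi(g)}{\ell(g)}-\frac12
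\qquad\text{for all }\phi\in Q,\ g\ne1 .
\end{equation}
Let $\Sigma$ be a compact subset of the unit tangent bundle $SM$ which is
disjoint from $-\Sigma$. Then there is $\phi_0\in Q$ with
$\oH(\phi_0)\le\frac12$, such that $\phi_0(g)=\ell(g)$ whenever the closed orbit
of $g$ lies in $\Sigma$.
\end{Lemma}

\begin{proof}
The invariant probability on the unit speed closed geodesic of $g$ has action
$\frac12$ and rotation vector $\de_g/\ell(g)$. So \eqref{closed} follows from
\eqref{alpha}.

Choose a smooth $\psi:SM\to[-1,1]$ with $\psi(-v)=-\psi(v)$ and $\psi=1$ on
$\Sigma$. Let $\sigma(x,y)$ be the integral of $\psi$ along the geodesic of $X$
from $x$ to $y$. Cut each side of a geodesic triangle at its internal point, so
that the two pieces issuing from each vertex have the same length. The tangent
vectors of two such pieces are at a distance which decays exponentially away from
the internal points, with uniform constants. Since $\psi$ is Lipschitz and odd,
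$\sigma(x,y)+\sigma(y,z)-\sigma(x,z)$ is bounded.

Let $\phi_0$ be given by \eqref{sigma}. Then $\phi_0(g)$ is the integral of
$\psi$ over the closed orbit of $g$. Moreover $\sigma\le d$, so by \eqref{LO}
\begin{align*}
T_tG_{\phi_0}(x)-G_{\phi_0}(x)
&\ge\min_y\Big\{\frac{d(x,y)^2}{2t}-d(x,y)\Big\}-C\\
&\ge-\frac t2-C .
\end{align*}
Hence $\oH(\phi_0)\le\frac12$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{TD}:}

(a) Applying \eqref{dom} to the iterates of a closed curve $\ga$ in $X$ we get
$\oint_\ga(L+\oH(\phi))\ge0$. So $\oH\ge c_u$.

For the converse we antisymmetrize a distance, as Calegari and Fujiwara
\cite{CF} do with word lengths. Let $e>c_u$ and put
$$
\mathcal F(x,v)=\max\{p(v)\mid H(x,p)\le e\}\le L(x,v)+e .
$$
By \eqref{cu} there is a smooth $w$ on $X$ with $\sup_XH(x,d_xw)<e$. Then $dw$ is
bounded, and there is $c>0$ with
\begin{equation}\label{fins}
c\,|v|\le\mathcal F(x,v)-d_xw(v)\le C\,|v| .
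\end{equation}
Let $\Phi(x,y)$ be the infimum of $\int\mathcal F$ over the curves from $x$ to
$y$. It is $\Ga$-invariant and Lipschitz, it satisfies the triangle inequality,
and $\Phi(x,y)+\Phi(y,x)\ge0$.

If a curve realizes $\Phi(x,y)$ up to an error $1$, then so does each subarc
between its own endpoints. By \eqref{fins} such a curve is a quasi-geodesic with
uniform constants. By the Morse lemma it passes at bounded distance from every
point $z$ of a minimal geodesic from $x$ to $y$. So
$\Phi(x,y)=\Phi(x,z)+\Phi(z,y)+O(1)$ for these $z$. Put
$$
\sigma(x,y)=\tfrac12\big(\Phi(x,y)-\Phi(y,x)\big)\le\Phi(x,y).
$$
This function is antisymmetric, Lipschitz and additive along minimal geodesics up
to a bounded error. Every geodesic triangle has a point at bounded distance from
its three sides, so $\sigma(x,y)+\sigma(y,z)-\sigma(x,z)$ is bounded. Let $\phi$
be given by \eqref{sigma}. For every curve,
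$$
G_\phi(\ga(t))-G_\phi(\ga(0))\le\Phi(\ga(0),\ga(t))+C\le\int_0^t(L+e)+C .
$$
By \eqref{LO}, $T_tG_\phi\ge G_\phi-et-C$, and so $\oH(\phi)\le e$.

(b) By \eqref{closed}, $\oH(\phi)\le\frac12$ implies $\phi(g)\le\ell(g)$. An orbit
of the geodesic flow never contains two opposite vectors, since its velocity would
vanish halfway between them. So Lemma~\ref{Lneg} applies with $\Sigma$ the closed
orbit of $g$, and it gives equality.
\qed

\section{Optimality of the rate}\label{Sopt}

The proof compares two counts. In time $t$ only $e^{O(t)}$ deck transformations
can be reached. The limit equation has many more than that number of velocities
at mutual distance of order $1/\log t$.

In both cases of Theorem~\ref{TB} the group $\Ga$ is acylindrically hyperbolic.
By \cite{Os} and \cite{DGO} it contains a hyperbolically embedded subgroup which
is the direct product of a finite group and a free group
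$\mathbb F=\langle a,b\rangle$. By Hull and Osin \cite{HO}, homogeneous
quasimorphisms of a hyperbolically embedded subgroup extend to the whole group.
We shall use only the following consequence:
\begin{equation}\label{ext}
\text{every homogeneous quasimorphism of $\mathbb F$ extends to an element of }Q .
\end{equation}
A {\it positive word} is a nonempty word in the letters $a$, $b$. Let
$\mathcal W_n$ be the set of the $2^n$ positive words
$$
aab\,u_1\cdots u_n,\qquad u_i\in\{ab,\,bb\}.
$$
The next lemma uses sums of the counting quasimorphisms of Brooks \cite{Br} over
non-overlapping words, a device found in \cite{Gr} and \cite{Ca}.

\begin{Lemma}\label{Ll1}
There is $c>0$, independent of $n$, such that for all real numbers $\lambda_w$
$$
\Big\|\sum_{w\in\mathcal W_n}\lambda_w\,\de_w\Big\|\ge
c\sum_{w\in\mathcal W_n}|\lambda_w| .
$$
\end{Lemma}

\begin{proof}
The words of $\mathcal W_n$ have the same length, end in $b$, and contain $aa$
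only as a prefix. Their inverses contain only the letters $a^{-1}$, $b^{-1}$. So
in a reduced word the occurrences of all these words and of their inverses are
pairwise disjoint.

Let $N_w(g)$ be the number of occurrences of $w$ in the reduced word
$g\in\mathbb F$, and put
$$
q=\sum_{w\in\mathcal W_n}\operatorname{sign}(\lambda_w)\,(N_w-N_{w^{-1}}).
$$
Then $q(g^{-1})=-q(g)$. Cutting a reduced word destroys at most one occurrence. A
product $gh$ with its cancellation involves three cuts, so $D(q)\le3$. The
homogeneous quasimorphism $\bar q$ has defect at most $12$, vanishes on $a$ and
$b$, and satisfies $\bar q(w)=\operatorname{sign}(\lambda_w)$.

Restriction to $\mathbb F$ is a bounded linear map between the Banach spaces of
homogeneous quasimorphisms of $\Ga$ and of $\mathbb F$. It is onto by \eqref{ext}.
By the open mapping theorem $\bar q$ has an extension $\phi\in Q$ with
$\|\phi\|\le1/c$, where $c$ depends only on $\mathbb F\subset\Ga$. Now evaluate
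$\phi$ on $\sum\lambda_w\de_w$.
\end{proof}

For $\phi_0\in Q$ consider the convex set
$$
\partial\oH(\phi_0)=\{k\in E\mid
\oH(\phi)\ge\oH(\phi_0)+(\phi-\phi_0)(k)\ \text{ for all }\phi\in Q\}.
$$
Put $l_w=d(o,wo)$ in case (a) of Theorem~\ref{TB} and $l_w=\ell(w)$ in case (b).
Let $k_w=\de_w/l_w$. Proposition~\ref{Pspace}(a), applied to the powers of $w$,
gives $\|k_w\|\le K$.

\begin{Lemma}\label{Lface}
There is $\phi_0\in Q$ such that $k_w\in\partial\oH(\phi_0)$ for every positive
word $w$.
\end{Lemma}

\begin{proof}
In case (a), $T_tG_\phi(o)$ is the minimum of $G_\phi$ on the ball of radius $t$
about $o$. For $t=m\,l_w$ this ball contains $w^{-m}o$. Letting $m\to\infty$ we get
$\oH(\phi)\ge\phi(k_w)$. Since $\oH(0)=0$, we may take $\phi_0=0$.

In case (b), let $\Sigma\subset SM$ be the closure of the union of the closed
orbits of all positive words. We show that $\Sigma$ is disjoint from $-\Sigma$.

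By \eqref{ext} there is $\phi_1\in Q$ which extends the homomorphism
$\mathbb F\to\Z$ sending $a$ and $b$ to $1$. Given a positive word $w$, let
$(g_j)_{j\in\Z}$ be the path in $\mathbb F$ with $g_0=1$ which spells
$\cdots www\cdots$. Then
$$
G_{\phi_1}(g_jo)-G_{\phi_1}(g_io)=j-i+O(1),\qquad d(g_jo,g_{j+1}o)\le C,
$$
uniformly in $w$. As $G_{\phi_1}$ is Lipschitz, $(g_jo)$ is a quasi-geodesic with
uniform constants. By the Morse lemma it is at uniformly bounded Hausdorff
distance from the oriented axis $\ga$ of $w$, and it has the same ends. Given $s$
and $t\ge0$, choose $g_io$ at bounded distance from $\ga(s)$, and then $j\ge i$
with $g_jo$ at bounded distance from $\ga(s+t)$. This gives
$$
G_{\phi_1}(\ga(s+t))-G_{\phi_1}(\ga(s))\ge c\,t-C,
$$
with $c>0$ and $C$ independent of $w$. By Proposition~\ref{Pspace}(a) and by
continuity, this inequality holds with a larger $C$ on every lift of every orbit
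in $\Sigma$. It cannot hold both for a geodesic and for its reverse.

Let $\phi_0$ be given by Lemma~\ref{Lneg}. Then $\phi_0(k_w)=1$, and by
\eqref{closed}
\[
\oH(\phi)\ge\phi(k_w)-\tfrac12\ge\oH(\phi_0)+(\phi-\phi_0)(k_w). \qedhere
\]
\end{proof}

\noindent{\bf Proof of Theorem~\ref{TB}:}

Let $\phi_0$ be as in Lemma~\ref{Lface}, and let $\kappa$ correspond in (T2) to
$\lambda=K(\|\phi_0\|+1)$. We claim that for every large $t$ there is
$k(t)\in\partial\oH(\phi_0)$ with $\|k(t)\|\le K$ and
\begin{equation}\label{miss}
\|G(y)-G(x)+t\,k(t)\|\ge\frac{c\,t}{\log t}
\qquad\text{whenever }d(x,y)\le\kappa t .
\end{equation}

Arrange $\mathcal W_n$ in $m=2^{n-1}$ pairs $\{w(i,0),w(i,1)\}$. For
$\xi\in\{0,1\}^m$ put
$$
k^\xi=\frac1m\sum_{i=1}^mk_{w(i,\xi_i)}\in\partial\oH(\phi_0).
$$
By Hoeffding's inequality, a Hamming ball of radius $m/4$ contains a fraction at
most $e^{-m/8}$ of $\{0,1\}^m$. So there are at least $e^{m/8}$ sequences $\xi$,
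any two of which differ in at least $m/4$ places. Since $l_w\le Cn$ on
$\mathcal W_n$, Lemma~\ref{Ll1} shows that the corresponding points $k^\xi$ are at
mutual distance at least $2c'/n$, for a fixed $c'>0$.

On the other hand, if $d(x,y)\le\kappa t$ then $G(y)-G(x)$ lies at bounded
distance from the set
$$
Z_t=\{\de_g\mid d(o,go)\le\kappa t+2\Delta\},
$$
which has at most $e^{Ct}$ elements. Take the least $n$ with $e^{m/8}>e^{Ct}$, so
that $n=O(\log t)$. The open balls of radius $c't/n$ about our points $-t\,k^\xi$
are disjoint, and one of them misses $Z_t$. This proves \eqref{miss}.

Discarding finitely many terms, assume that all $t_j=1/\e_j$ are large. The map
$G$ is unbounded, so we can choose $x_j\in X$ inductively in such a way that the
points $h_j=F_{\e_j}(x_j)$ are at mutual distance at least $K\kappa+K+1$. Put
$$
z_j=h_j-k(t_j),\qquad f(z)=\phi_0(z)+\inf_j\|z-z_j\| .
$$
Let $d(x_j,y)\le\kappa t_j$. Then $\|F_{\e_j}(y)-z_i\|\ge1$ for $i\ne j$, and
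$\|F_{\e_j}(y)-z_j\|\ge c/\log t_j$ by \eqref{miss}. Comparing with the datum
$G_{\phi_0}$ by means of (T2), and using \eqref{cell}, we get
\begin{equation}\label{low}
v^{\e_j}(x_j,1)\ge\phi_0(h_j)-\oH(\phi_0)+\frac c{|\log\e_j|}-C\e_j .
\end{equation}

Now let $k=k(t_j)$ and $S=\re k$. An $S$-superdifferential $(p,a)$ of $u$ has an
extension $\phi$ with $a+\oH(\phi)\le0$. Since $k\in\partial\oH(\phi_0)$,
$$
a+p(k)\le\phi_0(k)-\oH(\phi_0).
$$
So on the line $h_j+S$ the function $u$ is a subsolution of a linear transport
equation, and
\begin{equation}\label{up}
u(h_j,1)\le f(h_j-k)+\phi_0(k)-\oH(\phi_0)=\phi_0(h_j)-\oH(\phi_0).
\end{equation}
The theorem follows from \eqref{low} and \eqref{up}.
\qed

\section{Subcovers}\label{Ssub}

\noindent{\bf Proof of Theorem~\ref{TE}:}

Letting $n\to\infty$ in \eqref{cont} we see that $\oH|_W$ is locally Lipschitz, so
$u_0$ is well defined. Repeat the proof of Lemma~\ref{Lmain} with $W^*$ in place of
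both $E$ and $S$, and with $\pi\circ G$, $\oH|_W$ and $u_0$ in place of $G$, $H_S$
and $u_S$. The covector $p$ is now itself an element $\phi$ of $W$, so \eqref{cell}
applies to it and \eqref{aH} holds with right side $0$. Lemma~\ref{Lcut} is not
needed, because we can take $r=0$. The number $N$ no longer depends on $n$. Hence
$$
\big|T_t(f\circ G)(x)-u_0(\pi G(x),t)\big|\le C\Big(n^2+\frac tn\Big)
$$
for every integer $n\ge1$. For $t\ge1$ take $n=\lceil t^{1/3}\rceil$. For $t\le1$
the left side is at most $Ct$. In both cases it is at most $Ct^{2/3}$, and
rescaling as in the proof of Theorem~\ref{TA} gives the stated bound.

Finally, let $z\in E$ and take $x_\e$ as in Proposition~\ref{Pspace}(b). Then
$v^\e(x_\e,t)$ converges to $u(z,t)$ by Theorem~\ref{TA}, and to $u_0(\pi z,t)$ by
the bound just proved. So these two values agree.
\qed

\end{document}
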